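\documentclass[12pt,reqno]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Qbar}{\bar{\mathbb{Q}}}
\newcommand{\Fbar}{\bar{\mathbb{F}}_p}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\proj}{\mathbf{P}}
\newcommand{\aff}{\mathbf{A}}
\newcommand{\xx}{\mathbf{x}}

\DeclareMathOperator{\GL}{GL}
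\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\im}{Im}

\title{Lang's conjecture and monodromy at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We prove that integral points are not Zariski-dense on any smooth variety carrying a local system that has simple monodromy group and is not quasi-unipotent at infinity. If the local system is big, there are only finitely many integral points outside a proper closed subset that is independent of the number field. The local system need not be rigid or of geometric origin. The main step is geometric: the boundary divisor that records the largest eigenvalue of the local monodromy is nef and abundant.
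\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a smooth variety over $\Qbar \subset \CC$. (All varieties in this paper are irreducible and quasi-projective.) Call a set $\Sigma \subseteq X(\Qbar)$ \emph{integral} if it lies in $\XX(\OO_{F,S})$ for some number field $F$, finite set of places $S$, and finite type model $\XX$ of $X$ over $\OO_{F,S}$. The conjectures of Lang and Vojta \cite{Lan86} predict that no integral set is Zariski-dense if $X$ is of log general type. For curves, this is known by the theorems of Siegel and Faltings, and the hypothesis says exactly that the fundamental group is non-abelian. One would like the fundamental group to control integral points in higher dimension as well.

Its abelianization does so through the theorems of Laurent, Faltings, and Vojta on semi-abelian varieties \cite{Lau84,Fal91,Voj96}. Hast \cite{Has21} extended the Chabauty--Kim method to varieties of any dimension whose unipotent fundamental group satisfies a dimension hypothesis. The Ax--Schanuel conjecture that he assumed is now a theorem \cite{Chi21,GK21}, and Zehavi \cite{Zeh26} has proved Kim's dimension inequality for projective hyperbolic curves over $\Q$. Hast asked for varieties on which this approach gives new cases of Lang's conjecture, and proposed complements of divisors in $\proj^n$. We will see in \S\ref{section:complements} that for those, the unipotent fundamental group gives no case beyond Laurent's theorem. This leads to semisimple monodromy groups. The method of Lawrence and Venkatesh \cite{LV20,LS20} treats some of these, but it needs Galois representations with algebraic Frobenius eigenvalues, as supplied by a family of varieties. The condition used in this paper is purely topological.

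An \emph{arc} of $X$ is a smooth complex curve $C$ with a point $c$ and a morphism $C \setminus \{c\} \to X_\CC$. Its \emph{local monodromy}, for a linear representation $\rho$ of $\pi_1(X(\CC))$, is the image of a small positively oriented loop around $c$, defined up to conjugacy. We say $\rho$ is \emph{quasi-unipotent at infinity} if every local monodromy has a unipotent power. It is enough to test the loops around the boundary components of one simple normal crossings compactification. We say $\rho$ is \emph{big} if it has infinite image on the normalization of every positive-dimensional closed subvariety through a very general point of $X(\CC)$.

\begin{theorem}
  \label{thm:main}
  Let $X$ be a smooth variety over $\Qbar$, and let $G$ be a connected simple algebraic group of adjoint type. Let $\rho\colon \pi_1(X(\CC)) \to G(\CC)$ be a representation with Zariski-dense image that is not quasi-unipotent at infinity. Then there are a dense open subset $U \subseteq X$ and a non-constant morphism $f\colon U \to W$ such that $f(\Sigma \cap U)$ is finite for every integral set $\Sigma$. In particular, no integral set is Zariski-dense.

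  If $\rho$ is big, then $U$ can be chosen so that $\Sigma \cap U$ is finite for every integral set $\Sigma$.
\end{theorem}

(Every affine hyperbolic curve has such a representation into $\mathrm{PGL}_2$, so in dimension one this is Siegel's theorem. When $\rho$ is big, $X$ is of log general type by \cite[Thm.~A]{CDY22}, and the last assertion is the strong form of the Lang--Vojta conjecture for $X$.)

Read in the other direction, the theorem says that density of integral points forces a local monodromy theorem for all local systems.

\begin{corollary}
  \label{cor:monodromy}
  Suppose the smooth variety $X$ has a Zariski-dense integral set. Let $\LL$ be a complex local system on $X$, and let $\mathbf{H}$ be the Zariski closure of its monodromy group. Then:
  \begin{enumerate}
    \item Every local monodromy of $\LL$ is quasi-unipotent modulo the solvable radical $\Rad \mathbf{H}$.
    \item If $\LL$ is irreducible on every connected finite \'etale cover of $X$, then the ratio of any two eigenvalues of a local monodromy is a root of unity.
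  \end{enumerate}
\end{corollary}
\begin{proof}
  By the Chevalley--Weil theorem, the preimage of an integral set under a finite \'etale cover is integral. Arcs lift to such a cover, at the cost of replacing their local monodromy by a power. So we may assume $\mathbf{H}$ is connected. Then $\mathbf{H}/\Rad \mathbf{H}$ has an isogeny onto a product of simple adjoint groups, and (1) follows by applying Theorem \ref{thm:main} to each factor. In case (2), the group $\mathbf{H}$ acts irreducibly, so its radical consists of scalars.
\end{proof}

For example, let $\nabla$ be a flat connection on $\proj^n$ with logarithmic poles along a divisor $D$ defined over $\Qbar$, and suppose its monodromy is irreducible as in (2). If one of its residues has two eigenvalues whose difference is not rational, then integral points on $\proj^n \setminus D$ are not Zariski-dense. There is no condition on the singularities of $D$ or on its number of components.

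Theorem \ref{thm:main} assumes no positivity of the boundary of $X$, and it is not evident from the hypotheses that $X$ has even one non-constant regular function. The missing positivity comes from the following theorem, whose proof takes up most of the paper.

\begin{theorem}
  \label{thm:geometric}
  Let $X$ be a smooth variety over $k = \Qbar$ or $k = \CC$, and let $G$ and $\rho$ be as in Theorem \ref{thm:main}. Then there exist over $k$ a smooth projective variety $W$ with $1 \leq \dim W \leq \rank G$, an effective nef and big divisor $D_W$ on $W$, a proper birational morphism $\tilde{X} \to X$ with $\tilde{X}$ smooth, and a dominant morphism
  \[
    f\colon \tilde{X} \to W \setminus \Supp D_W
  \]
  whose general fibers are connected and have trivial monodromy under $\rho$. Moreover, for every integer $q$ there is a finite Galois cover $\pi\colon W' \to W$, with $W'$ normal, such that:
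  \begin{enumerate}
    \item For each irreducible component $E$ of $D_W$, the set $\pi^{-1}(E)$ has at least $q$ connected components.
    \item The normalization of $X$ in the field $k(X) \otimes_{k(W)} k(W')$ is \'etale over $X$.
  \end{enumerate}
\end{theorem}

\begin{corollary}
  \label{cor:functions}
  Let $X$ be a smooth complex variety whose regular functions are all constant. Then every Zariski-dense representation of $\pi_1(X)$ in a connected semisimple group is quasi-unipotent at infinity.
\end{corollary}
\begin{proof}
  Otherwise, Theorem \ref{thm:geometric} applies to some simple adjoint quotient. As $D_W$ is big, its complement has a non-constant regular function. This pulls back to $\tilde{X}$ and descends to $X$.
\end{proof}

Both theorems fail for $G = \mathbb{G}_m$. For the first, take $X = \mathbb{G}_m$. For the second, take the $\mathbb{G}_m$-torsor of a non-torsion line bundle of degree zero on an elliptic curve. Ruling out a non-abelian version of this last example is the main difficulty. The argument has three steps:
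\begin{enumerate}
  \item Attach to $\rho$ a divisor $D$ at infinity, and use a harmonic metric to write it, on a ramified cover, as the maximum of finitely many algebraically trivial divisors.
  \item Modulo a prime these divisors are torsion, so $D$ defines a fibration. Compare the fibrations at different primes, by means of the Chebotarev and Mordell--Weil theorems, to obtain a fibration in characteristic zero.
  \item Apply the Subspace Theorem on a cover of the base in which the boundary has many components.
\end{enumerate}

Step (3) is an instance of the method of Corvaja and Zannier \cite{CZ02}, as developed by Levin \cite{Lev09} and Autissier \cite{Aut11}. Faltings \cite{Fal02} and Zannier \cite{Zan05} used covers that split the boundary to study complements of branch curves, and further irreducible divisors with degenerate complement are constructed in \cite{AM22,CGMP26}. The closest predecessor of Theorem \ref{thm:geometric} is due to Loray, Pereira, and Touzet \cite{LPT16}, who showed that in the case $G = \mathrm{PGL}_2$ the representation factors through an orbifold curve. They also use the idea that a subvariety with small monodromy breaks up in finite covers. Spectral covers, and factorizations through varieties of dimension at most $\rank G$, appear in the work of Zuo \cite{Zuo96}; see \cite{CDY22} for the quasi-projective theory and for the analogue of Theorem \ref{thm:main} for holomorphic curves. What is new in Theorem \ref{thm:geometric} is the big divisor $D_W$ at infinity.

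Alp\"oge has very recently announced a proof, with a collaborator, of Vojta's conjecture. According to \cite[\S1.4]{Tur26}, the statements have been released without their proofs. Combined with \cite{CDY22}, that conjecture would also give the Diophantine conclusions above. We make no use of it, and Theorem \ref{thm:geometric} is of a different nature.

The paper is organized as follows. In \S\ref{section:divisor}, we construct the divisor $D$ and carry out step (1). In \S\ref{section:abundance}, we carry out step (2) and prove Theorem \ref{thm:geometric}. In \S\ref{section:integral}, we deduce Theorem \ref{thm:main}. In \S\ref{section:complements}, we return to complements of divisors in projective space, and \S\ref{section:future} lists what the method leaves open.

\section{Local monodromy as a divisor}
\label{section:divisor}
In this section and the next, $X$, $G$, and $\rho$ are as in Theorem \ref{thm:geometric}. We let $G$ act on its Lie algebra $\g$, of dimension $r$. This representation is faithful, irreducible, of determinant $1$, and defined over $\Q$. Eigenvalues always refer to it. We will twice use the fact that a finitely generated subring of $\CC$ embeds in $\Z_\ell$ for some prime $\ell$ \cite{Cas76}.

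We begin with a reduction, which is a variant of Grothendieck's proof of the local monodromy theorem.

\begin{lemma}
  \label{lemma:conjugate}
  It suffices to prove Theorem \ref{thm:geometric} when some local monodromy has an eigenvalue $\lambda$ with $|\lambda| \neq 1$.
\end{lemma}
\begin{proof}
  Choose an arc, with loop $\gamma$, such that $\rho(\gamma)$ has an eigenvalue $\lambda$ of infinite order. Embed in $\Z_\ell$ the ring generated by $\lambda^{\pm 1}$ and the matrix entries of $\rho$. Then $\rho$ extends to a continuous representation $\hat{\rho}$ of the \'etale fundamental group of $X_\CC$ in $G(\Q_\ell)$. The powers $\lambda^a$ with $a \in \hat{\Z}^\times$ take uncountably many values. Choose $a$ such that $\lambda^a$ is transcendental, and an embedding $\iota\colon \Q_\ell \to \CC$ such that $|\iota(\lambda^a)| \neq 1$.

  For an automorphism $\sigma$ of $\CC$, the schemes $X_\CC$ and $X^\sigma_\CC$ are isomorphic. The resulting isomorphism of \'etale fundamental groups acts on the inertia group $\hat{\Z}(1)$ of an arc through the cyclotomic character. That character is surjective, so we can choose $\sigma$ such that the loop of the conjugate arc corresponds to $\gamma^a$. Then $\iota \circ \hat{\rho}$ restricts to a Zariski-dense representation of $\pi_1(X^\sigma(\CC))$ with the desired property. The conclusions of the theorem can be transported back by $\sigma^{-1}$, since $\sigma$ preserves $k$ and triviality of the monodromy on a subvariety can be tested on $\hat{\rho}$.
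\end{proof}

Assume from now on that such a $\lambda$ exists. Choose a $\Q$-linear map $\vartheta\colon \R \to \Q$ with $\vartheta(\log|\lambda|) \neq 0$, and define a homomorphism
\[
  \wt\colon \CC^\times \to \Q, \qquad \wt(z) = \vartheta(\log|z|).
\]
Every local monodromy is a product of commuting loops around the boundary components of a fixed simple normal crossings compactification. After scaling, we may therefore assume that $\wt$ takes integer values on all their eigenvalues. We remain free to replace $\wt$ by a positive integer multiple.

\subsection{Weights}
Let $Y$ be a smooth projective variety with a simple normal crossings divisor $B$ and a morphism $Y \setminus B \to X$. If $y \in Y(\CC)$ lies on exactly $h$ components of $B$, the local fundamental group of $Y \setminus B$ at $y$ is $I_y = \Z^h$. It decomposes $\g$ into joint generalized eigenspaces, with characters $\chi\colon I_y \to \CC^\times$. We call the linear forms $\wt \circ \chi$ the \emph{weights} at $y$. Counted with multiplicity, there are $r$ of them, and their sum is zero. They are constant along each open stratum of $B$. The weights at a point $y'$ near $y$ are their restrictions to $I_{y'} \subseteq I_y$.

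An arc centered at $y$ has a vector of contact orders $m \in \Z_{>0}^h$. Its loop is $m \in I_y$, and every such $m$ occurs. A divisor $A$ supported on $B$ defines a linear form $A_y$ on $I_y$, with $\ord_c A = A_y(m)$.

\begin{lemma}
  \label{lemma:D}
  There are a simple normal crossings compactification $\bar{X}$ of $X$ over $k$ and an effective divisor $D \neq 0$, supported on the boundary, such that for every arc
  \[
    \ord_c D = \max \{\wt(\lambda) : \lambda \text{ is an eigenvalue of the local monodromy}\}.
  \]
\end{lemma}
\begin{proof}
  Start with any projective simple normal crossings compactification. Let $D^0$ be the boundary divisor whose coefficient on each component is the displayed maximum for the loop around that component. If $\alpha$ is a weight at $x$, then $D^0_x - \alpha$ has non-negative integer coefficients, so it defines a monomial in local equations of the boundary components through $x$. Since weights are compatible with restriction, the ideals generated by these monomials glue to a coherent ideal sheaf. It is defined over $k$ and trivial on $X$.

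  Let $\bar{X}$ be a log resolution of this ideal sheaf that is an isomorphism over $X$. The ideal becomes $\OO(-D^1)$, and we let $D$ be the pullback of $D^0$ minus $D^1$. Along an arc with contact orders $m$ at $x$, its order is
  \[
    D^0_x(m) - \min_\alpha \bigl(D^0_x(m) - \alpha(m)\bigr) = \max_\alpha \alpha(m).
  \]
  As the weights sum to zero, this is non-negative, and it is positive unless every $\alpha(m)$ vanishes. So $D$ is effective and non-zero.
\end{proof}

By a \emph{model} we mean a smooth projective variety $Y$ with a surjective, generically finite morphism to $\bar{X}$, such that the preimage $B$ of the boundary is a simple normal crossings divisor. We put $Y^\circ = Y \setminus B$ and keep the names $D$ and $\rho$ for the pullbacks. The image of $\pi_1(Y^\circ)$ in $\pi_1(X)$ has finite index, so $\rho$ is still Zariski-dense.

At a point $y$ of a model, the linear form $D_y$ is the maximum of the weights on the positive cone. Hence it is itself a weight, and it is strictly larger than every other weight on the interior of the cone. Let $\g_y \subseteq \g$ be the sum of the generalized eigenspaces of weight $D_y$, and put
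\[
  e(y) = \dim \g_y \geq 1.
\]
This is the multiplicity of the maximum in Lemma \ref{lemma:D}, for any arc centered at $y$. So $e$ is a constructible function pulled back from $\bar{X}$. Since the weights sum to zero, $e(y) < r$ if and only if $y \in \Supp D$.

\subsection{The spectral cover}
The weights can be made single-valued on a suitable model. For this we need the following combination of \cite[Thm.~1.1]{Moc04} and the table in \cite[\S5]{Sim90}.

\begin{theorem}[Mochizuki, Simpson]
  \label{thm:harmonic}
  A semisimple complex local system of rank $r$ on $X$ has a tame pluriharmonic metric. Its Higgs field $\theta$ satisfies $\theta \wedge \theta = 0$, and the coefficients of $\det(T - \theta)$ extend to logarithmic symmetric differentials on $\bar{X}$. The pullback to any arc is a tame harmonic bundle, and the eigenvalues $\lambda_j$ of its local monodromy and $\beta_j$ of the residue of its Higgs field can be numbered so that
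  \[
    \log|\lambda_j| = c_0 \im \beta_j \qquad (1 \leq j \leq r).
  \]
  Here $c_0 = \pm 4\pi$ is a universal constant.
\end{theorem}

\begin{proposition}
  \label{prop:spectral}
  After scaling $\wt$, there are a model $Y$ over $\CC$ and divisors $A_1, \dots, A_r$, supported on $B$ and algebraically equivalent to zero, such that the weights at every $y \in Y$ are $A_{1,y}, \dots, A_{r,y}$.
\end{proposition}
\begin{proof}
  Apply Theorem \ref{thm:harmonic} to $\g$. In the direct sum of $r$ copies of the logarithmic cotangent bundle of $\bar{X}$, consider the tuples $(\omega_j)$ with $\prod_j (T - \omega_j) = \det(T - \theta)$. They form a scheme finite over $\bar{X}$. It surjects onto $\bar{X}$, because commuting matrices can be simultaneously triangularized. Let $Y$ be a model obtained by resolving a component that dominates $\bar{X}$. It carries tautological forms $\omega_j \in H^0(Y, \Omega^1_Y(\log B))$.

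  The residue of $\omega_j$ along a component $E$ of $B$ is a holomorphic function on $E$, hence constant. Put $R_j = \sum_E \Res_E(\omega_j) E$, a divisor with complex coefficients. The residue of $\omega_j$ along an arc is $\ord_c R_j$. By the residue theorem, $R_j$ has degree zero on every curve not contained in $B$. Such curves span the space of curve classes, so $R_j$ is numerically trivial.

  Let $A_j$ be obtained by applying the $\Q$-linear map $z \mapsto \vartheta(c_0 \im z)$ to the coefficients of $R_j$. Numerical triviality is a system of linear equations with integer coefficients, so $A_j$ is numerically trivial. After scaling $\wt$, it is an integral divisor algebraically equivalent to zero. By Theorem \ref{thm:harmonic}, for every $y$ and every $m \in I_y$ with positive entries,
  \[
    \prod_j \bigl(T - A_{j,y}(m)\bigr) = \prod_\alpha \bigl(T - \alpha(m)\bigr),
  \]
  where $\alpha$ runs over the weights at $y$. This is therefore an identity of polynomials in $T$ and $m$, and unique factorization finishes the proof.
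\end{proof}

On this model, the divisors $D_j := D - A_j$ are effective and algebraically equivalent to $D$, and
\begin{equation}
  \label{eqn:e}
  e(y) = \#\{j : y \notin \Supp D_j\}, \qquad \bigcap_j \Supp D_j = \emptyset, \qquad \sum_j A_j = 0.
\end{equation}

\begin{corollary}
  \label{cor:nef}
  On every model, $D$ is nef, and $e$ is constant on each irreducible curve $C$ with $D \cdot C = 0$.
\end{corollary}
\begin{proof}
  Both $D$ and $e$ come from $\bar{X}$, so we may work on the model of Proposition \ref{prop:spectral}. Some $D_j$ does not contain $C$, and so $D \cdot C = D_j \cdot C \geq 0$. If $D \cdot C = 0$, then each $D_j$ either contains $C$ or is disjoint from it, and we apply \eqref{eqn:e}.
\end{proof}

\subsection{Finite covers}
Let $Y$ be any model. Embed the ring generated by the matrix entries of $\rho$ in some $\Z_\ell$, and let $\Gamma \subseteq \GL_r(\Z_\ell)$ be the closure of $\rho(\pi_1(Y^\circ))$. For an open normal subgroup $N \subseteq \Gamma$, put $\Gamma_N = \Gamma/N$, and let $Y_N \to Y$ be the normalization of $Y$ in the corresponding $\Gamma_N$-cover of $Y^\circ$.

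\begin{lemma}
  \label{lemma:split}
  Let $\Omega \subseteq \Supp D$ be a non-empty locally closed subset on which $e$ is constant, and let $\Omega_N$ be its preimage in $Y_N$. Then the number of connected components of $\Omega_N$ tends to infinity as $N$ shrinks. Moreover, there are arbitrarily small $N$ such that $\Gamma_N$ acts faithfully on the set of these components.
\end{lemma}
\begin{proof}
  We may assume $\Omega$ is connected. For $y \in \Omega$ and a small polydisk $P$ around $y$, the subspace $\g_y$ defines a local subsystem of $\g$ on $P \setminus B$. For $y' \in P$, the form $D_{y'}$ is the restriction of $D_y$, so $\g_y \subseteq \g_{y'}$. If $y' \in \Omega$, the dimensions agree and we have equality.

  These subsystems thus form a section over $\Omega$ of the sheaf that assigns to an open set $P \subseteq Y(\CC)$ the set of local subsystems on $P \setminus B$. On a metrizable space, a section over a subset extends to an open neighborhood \cite[II.3.3]{God58}. We obtain a connected open set $O \supseteq \Omega$ and a local subsystem on $O \setminus B$ of rank $e$, with $0 < e < r$. Since $\g$ is irreducible under $G$, the closure $\Lambda \subseteq \Gamma$ of the image of $\pi_1(O \setminus B)$ is not Zariski-dense in $G$. As $G$ is connected, simple, and adjoint, $\Lambda$ has infinite index in $\Gamma$ and contains no non-trivial normal subgroup of $\Gamma$.

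  The connected components of the preimage of $O \setminus B$ in $Y_N$ are indexed by $\Gamma/N\Lambda$. Since $Y_N$ is normal, so are those of the preimage of $O$. This gives an equivariant surjection $\pi_0(\Omega_N) \to \Gamma/N\Lambda$, which proves the first claim.

  For the second, let $N'$ be the intersection of the conjugates of $N\Lambda$. Then $N'\Lambda = N\Lambda$, and $\Gamma/N'$ acts faithfully on $\Gamma/N'\Lambda$. The groups $N'$ decrease with $N$. Their intersection is a normal subgroup contained in $\Lambda$, hence trivial. By compactness, they become arbitrarily small.
\end{proof}

\section{Abundance for the monodromy divisor}
\label{section:abundance}
In this section, we prove Theorem \ref{thm:geometric}. Let $n = \dim X$. Let $\nu$ be the numerical dimension of the nef divisor $D$, that is, the largest integer such that $D^\nu \cdot H^{n - \nu} > 0$ for $H$ ample. Since $D$ is effective and non-zero, $\nu \geq 1$. The numerical dimension and the Iitaka dimension $\kappa(D)$ do not depend on the model or on the ground field. The heart of the matter is the following statement.

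\begin{proposition}
  \label{prop:abundance}
  We have $\kappa(D) = \nu \leq \rank G$.
\end{proposition}

We first explain how it implies the theorem.

\begin{proof}[Proof of Theorem \ref{thm:geometric}]
  By \cite[Prop.~2.1]{Kaw85}, a nef divisor with $\kappa = \nu$ becomes, on a birational modification, $\Q$-linearly equivalent to the pullback of a nef and big divisor by a morphism with connected fibers. Since $D$ is effective, after scaling $\wt$ we obtain over $k$ a model $Y$ birational to $\bar{X}$, a surjection $f\colon Y \to W$ with connected fibers onto a smooth projective variety of dimension $\nu$, and an effective nef and big divisor $D_W$ with $D = f^* D_W$.

  Choose a dense open $W^\circ \subseteq W \setminus \Supp D_W$ over which $Y^\circ \to W$ is a topological fiber bundle. Blowing up $W$ outside $W^\circ$, and $Y$ outside $f^{-1}(W^\circ)$, we may assume $W \setminus W^\circ$ is a simple normal crossings divisor. Put $\tilde{X} = Y^\circ$. Its image avoids $\Supp D_W$ because $D$ is supported on $B$.

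  Let $Y_N \to W_N \to W$ be the Stein factorization. The group $\Gamma_N$ acts on $W_N$ with quotient $W$. By Corollary \ref{cor:nef}, the function $e$ is constant on the fibers of $f$. Hence each component $E$ of $D_W$ has a dense open subset $E^\circ$ such that $e$ is constant on $\Omega = f^{-1}(E^\circ)$. The connected components of $\Omega_N$ correspond to those of the preimage of $E^\circ$ in $W_N$. By Lemma \ref{lemma:split}, the number of irreducible components of the preimage of $E$ tends to infinity, and $\Gamma_N$ acts faithfully on $W_N$ for arbitrarily small $N$.

  For such $N$, the degree of $W_N \to W$ is $|\Gamma_N|$. So $k(Y_N) = k(X) \otimes_{k(W)} k(W_N)$, and the cover $Y_N$ is trivial over the fibers of $Y^\circ$ above $W^\circ$. Letting $N$ shrink, we see that $\rho$ is trivial on these fibers. Over $W^\circ$ it therefore comes from a representation of $\pi_1(W^\circ)$, and $W_N$ is \'etale over $W^\circ$.

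  A normal cover branched along a simple normal crossings divisor is, locally in the analytic topology, a quotient of a Kummer cover. So the preimage of $E$ in $W_N$ is locally irreducible, and its irreducible components are disjoint. Thus $W' = W_N$ satisfies (1) if $N$ is small enough. It satisfies (2) because $Y_N$ is defined by a finite quotient of $\pi_1(X)$.
\end{proof}

For the rest of this section, $Y$, $A_j$, and $D_j$ are as in Proposition \ref{prop:spectral} and \eqref{eqn:e}.

\subsection{Essential strata}
A \emph{stratum} of codimension $h$ is an irreducible component $Z$ of an intersection of $h$ components of $B$. It is smooth and projective. We call it \emph{essential} if the weights at a general point $z \in Z$ span $\Hom(I_z, \Q)$. In that case $\rho$ is injective on $I_z$.

\begin{lemma}
  \label{lemma:essential}
  The cycle class $D^h$ is algebraically equivalent to a non-negative combination of essential strata of codimension $h$. Moreover, $\nu \leq \rank G$.
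\end{lemma}
\begin{proof}
  For $h = 0$, take the stratum $Y$. Now let $Z$ be essential of codimension $h$, with general point $z$, and choose $j$ such that $z \notin \Supp D_j$. Then $D \cdot Z$ is equivalent to $D_j \cdot Z$, a non-negative combination of strata $Z' \subseteq Z \cap \Supp D_j$ of codimension $h + 1$. At a general point $z' \in Z'$, the form $D_{j,z'} = D_{z'} - A_{j,z'}$ is a difference of two weights. It is non-zero, and it vanishes on the corank one subgroup $I_z \subset I_{z'}$. Since the restrictions of the weights span $\Hom(I_z, \Q)$, the stratum $Z'$ is essential. This proves the first claim by induction.

  In particular, there is an essential stratum of codimension $\nu$. At its general point $z$, let $M \subseteq G$ be the Zariski closure of the group of semisimple parts of $\rho(I_z)$. This group is diagonalizable, and the weights lie in the image of a homomorphism from its character group to $\Hom(I_z, \Q)$. So $\nu \leq \dim M \leq \rank G$.
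\end{proof}

\subsection{Reduction modulo $p$}
\label{subsection:reduction}
Fix a finitely generated field $k_0 \subset \CC$ over which $Y$ and all the strata are defined. The covers $Y_N$ are defined over $\bar{k}_0$. Any finite amount of data over $\bar{k}_0$ is defined over a finite Galois extension $k_1/k_0$. It spreads out over a ring $R_1$ with fraction field $k_1$, which we take to be a Galois \'etale extension of a smooth $\Z$-algebra $R_0$ with fraction field $k_0$. By a \emph{general reduction} we mean the geometric fiber, over $\Fbar$, at any closed point $s$ of a suitable dense open subset of $\operatorname{Spec} R_1$. This open set may depend on the data, and in particular on $N$. We mark reductions with a subscript $s$ where needed.

Over $\Fbar$, algebraically trivial line bundles are torsion; compare Keel's use of this fact in \cite{Kee99}. So on a general reduction there are an integer $M > 0$ and rational functions $f_j$, all depending on $s$, with $\dv f_j = M A_j$. By \eqref{eqn:e},
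\[
  g_s = (f_1^{-1} : \dots : f_r^{-1})\colon Y_s \to \proj^{r-1}
\]
is a morphism, and the coordinate hyperplanes pull back to the divisors $M D_j$. Its image has dimension $\nu$, because intersection numbers are unchanged by reduction.

Let $\FF_N$ be the algebraic closure of $\Fbar(f_1, \dots, f_r)$ in the function field of $Y_{N,s}$. The product of the $f_j$ is constant, so each $f_j$ is algebraic over the field generated by their ratios. Hence $\FF_N$ is the function field of the Stein factorization of $Y_{N,s} \to \proj^{r-1}$, and it has transcendence degree $\nu$.

\begin{lemma}
  \label{lemma:faithful}
  There are arbitrarily small $N$ such that $\Gamma_N$ acts faithfully on $\FF_N$ in a general reduction.
\end{lemma}
\begin{proof}
  Let $\Omega \subseteq \Supp D$ be the set where $e$ attains its minimum. By \eqref{eqn:e}, it is a union of intersections of the $D_j$, so $\Omega_s$ is a union of fibers of $g_s$. Using Lemma \ref{lemma:split}, choose $N$ such that $\Gamma_N$ acts faithfully on $\pi_0(\Omega_N)$. The same then holds for $\pi_0(\Omega_{N,s})$. An element acting trivially on $\FF_N$ preserves each fiber of the Stein factorization. These fibers are connected, so it preserves each connected component of $\Omega_{N,s}$, and it is the identity.
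\end{proof}

\subsection{Torsion on the essential strata}
The order $M$ may be unbounded as $s$ varies, so the maps $g_s$ need not lift to characteristic zero. However, Lemma \ref{lemma:faithful} says that one fixed cover $Y_N$ is pulled back from the bases of all these fibrations. This has the following consequence.

\begin{lemma}
  \label{lemma:torsion}
  Let $Z$ be an essential stratum of codimension $\nu$. Then $\OO(A_j)|_Z$ is a torsion line bundle for every $j$.
\end{lemma}
\begin{proof}
  Let $t_1, \dots, t_\nu$ be rational functions over $k_0$ that define the components of $B$ at the generic point of $Z$. Since $Z$ is essential, there are an integer $d > 0$ and integer combinations $A'_1, \dots, A'_\nu$ of the $A_j$ such that $A'_i = \dv t_i^d$ near that generic point. The divisor
  \[
    L_i = (A'_i - \dv t_i^d)|_Z
  \]
  represents $\OO(A'_i)|_Z$. It is enough to prove, for every such choice, that the classes $[L_i]$ are torsion. Indeed, $d A_j$ is the sum of a combination of the $A'_i$ and a divisor $A^0$ whose support does not contain $Z$, and $A'_1 + A^0$ is another valid choice of $A'_1$.

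  \emph{Step 1: a valuation.} Let $w$ be the monomial valuation of the function field of $Y$, centered on $Z$, that gives the $t_i$ fixed positive real values linearly independent over $\Q$. Its value group is generated by the $w(t_i)$, and its residue field is the function field of $Z$.

  Take $N$ as in Lemma \ref{lemma:faithful}, and put $m = |\Gamma_N|$. Let $Z_N \subseteq Y_N$ be an irreducible component of the preimage of $Z$, and let $\Delta \subseteq \Gamma_N$ be its stabilizer. We claim that $w$ has only one extension $w_N$ centered on $Z_N$. By Abhyankar's lemma, if we adjoin $m$-th roots of the $t_i$ and normalize, the local rings above $Z_N$ are regular with parameters $t_i^{1/m}$. They are permuted transitively by the Galois group over $Y_N$. A real valuation that dominates a regular local ring, and takes linearly independent values on a regular system of parameters, is determined by those values. This proves the claim.

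  So $\Delta$ is the decomposition group of $w_N$, and its fixed field has the same value group and residue field as $w$. Every non-zero $\Delta$-invariant rational function on $Y_N$ can thus be written as $t^b u$, with $b \in \Z^\nu$ and $w_N(u) = 0$, and the residue $\bar{u}$ is a rational function on $Z$. Define
  \[
    \delta(t^b u) = d \cdot \dv \bar{u} - \sum_i b_i L_i.
  \]
  This is a homomorphism to the group of divisors on $Z$, and the class of $\delta(t^b u)$ is $-\sum b_i [L_i]$. All of this holds equally in a general reduction, where $p \nmid m$.

  \emph{Step 2: the valuation on $\FF_N$.} In a general reduction, let $f'_i$ be the monomial in the $f_j$ with divisor $M A'_i$. Then $f'_i = t_i^{Md} u_i$ with $\dv \bar{u}_i = M L_i$, and so $\delta(f'_i) = 0$. The values $w_N(f'_i)$ are linearly independent, and $\FF_N$ has transcendence degree $\nu$. By Abhyankar's inequality, the residue field of $w_N$ on $\FF_N$ is $\Fbar$. We draw two conclusions.

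  First, $\Delta$ acts faithfully on $\FF_N$, preserves the valuation, and acts trivially on the residue field. It is thus an inertia group of order prime to $p$, so \emph{$\Delta$ is abelian}.

  Second, if $\psi \in \FF_N^\times$ is $\Delta$-invariant, then $\psi^{Md}$ is the product of a monomial in the $f'_i$ and an element of value zero with constant residue. Hence
  \begin{equation}
    \label{eqn:delta}
    \delta(\psi) = 0.
  \end{equation}

  \emph{Step 3: a Galois-invariant divisor class.} Return to characteristic zero, and let $\chi$ be a character of $\Delta$. By the normal basis theorem, there is a non-zero rational function $\xi$ on $Y_N$, over $\bar{k}_0$, on which $\Delta$ acts by $\chi$. The ring $\OO_{Y_N, Z_N}^\Delta$ is essentially \'etale over $\OO_{Y,Z}$, so it is a regular local ring with parameters $t_i$. In particular it is factorial. As $Y_N \to Y$ is \'etale outside $B$, the order of $\xi^m$ at each prime element other than the $t_i$ is divisible by $m$. After multiplying $\xi$ by a $\Delta$-invariant function, we may therefore assume
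  \begin{equation}
    \label{eqn:kummer}
    \xi^m = t^b u, \qquad u \in (\OO_{Y_N, Z_N}^\Delta)^\times.
  \end{equation}
  Define a $\Q$-divisor on $Z$ by $\Theta = \delta(\xi^m)/m$.

  Spread out $\xi$, the identity \eqref{eqn:kummer}, and $\Theta$ as in \S\ref{subsection:reduction}. In a general reduction, $\Delta$ acts faithfully on $\FF_N$, so there is also some $\psi \in \FF_N^\times$ on which it acts by $\chi$. Then $\xi/\psi$ is $\Delta$-invariant, and \eqref{eqn:delta} applied to $\psi^m$ gives
  \[
    \Theta_s = \delta(\xi/\psi).
  \]
  It follows that $\Theta$ has integer coefficients. It also follows that the class of $\Theta_s$ is an integer combination of the $[L_i]$. These are defined over $k_0$, so $[\Theta_s]$ is fixed by the Frobenius element of $s$ in $\Gal(k_1/k_0)$.

  Let $\sigma \in \Gal(k_1/k_0)$. By the Chebotarev theorem for schemes of finite type over $\Z$ \cite[Thm.~7]{Ser65}, the closed points $s$ with Frobenius element $\sigma$ are Zariski-dense. The line bundle $\OO(\sigma\Theta - \Theta)$ is trivial on the fibers over those points. Triviality on fibers is a closed condition, so it is trivial on the generic fiber. Hence $[\Theta]$ lies in the group
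  \[
    P = \Pic(Z_{\bar{k}_0})^{\Gal(\bar{k}_0/k_0)},
  \]
  and we have shown that
  \begin{equation}
    \label{eqn:divisible}
    \sum_i b_i [L_i] = -m[\Theta] \in mP.
  \end{equation}

  \emph{Step 4: conclusion.} The group $P$ does not depend on $N$ or $\chi$. It is finitely generated, by the theorem of the base and the Mordell--Weil theorem over finitely generated fields \cite[Ch.~6]{Lan83}. Suppose some $[L_i]$ has infinite order. Then there is a homomorphism $\tau\colon P \to \Z$ such that the vector $a = (\tau[L_1], \dots, \tau[L_\nu])$ is non-zero. View $a$ as an element of $I_z = \Z^\nu$, for general $z \in Z$.

  Up to conjugacy, the image of $I_z$ in $\Gamma_N$ is the inertia subgroup of $\Delta$. By \eqref{eqn:kummer}, continuation along the loop $a$ multiplies $\xi$ by $\exp(2\pi\sqrt{-1} \sum_i a_i b_i/m)$. Applying $\tau$ to \eqref{eqn:divisible} shows that this factor is $1$. So the image of $a$ is killed by every character $\chi$ of the abelian group $\Delta$, that is, $\rho(a) \in N$. As $N$ is arbitrarily small, $\rho(a) = 1$. This contradicts the injectivity of $\rho$ on $I_z$.
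\end{proof}

\subsection{The fibration in characteristic zero}
We now finish the proof of Proposition \ref{prop:abundance}. The bound on $\nu$ is in Lemma \ref{lemma:essential}. If $\nu = n$, then $D$ is big, so assume $\nu < n$.

Let $J$ be the quotient of $\Alb(Y)$ by the images of the Albanese varieties of all the essential strata $Z$ of codimension $\nu$. The induced map $\alpha\colon Y \to J$ contracts each of these strata to a point. Dually, $\Pic^0(J)$ is the identity component of the kernel of $\Pic^0(Y) \to \prod_Z \Pic^0(Z)$. By Lemma \ref{lemma:torsion}, after scaling $\wt$ we have $A_j \sim \alpha^* M_j$ for some $M_j \in \Pic^0(J)$.

Let $H_J$ be three times an ample divisor on $J$, so that each $H_J + M_j$ is base point free. We have
\[
  D + \alpha^* H_J \sim D_j + \alpha^*(H_J + M_j)
\]
for every $j$, and the $D_j$ have no common point. So $D + \alpha^* H_J$ is base point free. Let $g\colon Y \to T$ be the associated morphism with connected fibers onto a normal projective variety. Since $D$ is nef, every curve contracted by $g$ is contracted by $\alpha$, and so $\alpha$ factors through $g$. Hence $D \sim g^* D_T$ for a nef Cartier divisor $D_T$, of numerical dimension $\nu$. It remains to show that $\dim T = \nu$, for then $D_T$ is big and $\kappa(D) = \nu$.

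The dimension of $T$ is the numerical dimension of $D + \alpha^* H_J$, which we may compute in a general reduction. By Lemma \ref{lemma:essential}, for $H$ ample on $Y$,
\[
  D^\nu \cdot \alpha^* H_J \cdot H^{n - \nu - 1} = 0.
\]
On $Y_s$, the class $(MD)^\nu$ is represented by the preimage under $g_s$ of a general linear space of codimension $\nu$. This is a positive combination of the components of finitely many general fibers. So $\alpha$ contracts each component of a general fiber of $g_s$, and the image of $(g_s, \alpha)$ has dimension $\nu$. Therefore $MD + \alpha^* H_J$ has numerical dimension $\nu$, and so does $D + \alpha^* H_J$.
\qed

\section{Implications for integral points}
\label{section:integral}
In this section, we deduce Theorem \ref{thm:main} from Theorem \ref{thm:geometric}. The Diophantine step is the following lemma.

\begin{lemma}
  \label{lemma:subspace}
  Let $W$ be a smooth projective variety over $\Qbar$ of dimension $\nu \geq 1$, and let $D_W$ be an effective nef and big divisor. There is an integer $q$ with the following property. Let $\pi\colon W' \to W$ be a finite Galois cover, with $W'$ normal, such that the preimage of each component of $D_W$ has at least $q$ connected components. Then there are regular functions $\phi_1, \dots, \phi_M$ on $W' \setminus \pi^{-1}(\Supp D_W)$, and a dense open subset $W''$ of this variety, such that
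  \[
    \{x \in W''(F) : \phi_j(x) \in \OO_{F,S} \text{ for all } j\}
  \]
  is finite for every number field $F$ over which these data are defined and every finite set of places $S$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
  Take $W$, $D_W$, and $f$ from Theorem \ref{thm:geometric}, then $q$ from Lemma \ref{lemma:subspace}, and then $W'$ from Theorem \ref{thm:geometric}. Let $X' \to X$ be the resulting finite \'etale cover. The normal variety $X' \times_X \tilde{X}$ maps to $W' \setminus \pi^{-1}(\Supp D_W)$, and it is proper and birational over $X'$. So the $\phi_j$ define regular functions on $X'$. Choose a dense open $U \subseteq X$ over which $\tilde{X} \to X$ is an isomorphism, and such that $f(U)$ avoids $\pi(W' \setminus W'')$.

  Let $\Sigma$ be an integral set. By the Chevalley--Weil theorem, its preimage $\Sigma'$ in $X'$ is integral. Hence, for some $F$ and $S$, the points of $\Sigma'$ are defined over $F$, and the $\phi_j$ take values in $\OO_{F,S}$ on them. By the lemma, the points of $\Sigma'$ lying over $U$ have finitely many images in $W'$. So $f(\Sigma \cap U)$ is finite.

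  If $\rho$ is big, the general fibers of $f$ are points, since $\rho$ is trivial on them. We then shrink $U$ so that $f$ is injective on it.
\end{proof}

To prove the lemma, we use the Subspace Theorem with Vojta's refinement on the exceptional set \cite{Voj89}, in the form used in \cite{Lev09}. Normalize the absolute values of $F$ to satisfy the product formula, and write $\|\xx\|_v = \max_j |x_j|_v$ and $h(\xx) = \sum_v \log \|\xx\|_v$. The set $S$ always contains the archimedean places.

\begin{theorem}[Schmidt, Schlickewei, Vojta]
  \label{thm:subspace}
  Let $\mathcal{L}$ be a finite set of non-zero linear forms in $M$ variables over $\Qbar$. There is a finite union of hyperplanes $\mathcal{H} \subset \proj^{M-1}$, depending only on $\mathcal{L}$, with the following property. For every number field $F$ containing the coefficients, every finite set of places $S$, and every $\varepsilon > 0$, all but finitely many $\xx \in \proj^{M-1}(F) \setminus \mathcal{H}$ satisfy
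  \[
    \sum_{v \in S} \max_{\mathcal{B}} \sum_{l \in \mathcal{B}} \log \frac{\|\xx\|_v}{|l(\xx)|_v} \leq (M + \varepsilon) h(\xx),
  \]
  where $\mathcal{B}$ runs over the linearly independent subsets of $\mathcal{L}$.
\end{theorem}

\begin{proof}[Proof of Lemma \ref{lemma:subspace}]
  Let $a$ be the sum of the coefficients of $D_W$. Choose an ample divisor $H$ such that $H$, $H - D_W$, and $H + E$ are base point free for every component $E$ of $D_W$. Take
  \[
    q > 8a\nu(4a + 1)^{\nu - 1} \frac{H^{\nu - 1} \cdot D_W}{D_W^\nu}.
  \]
  Let $\pi$ be as in the statement, and put $L = \pi^* D_W$. Since $L$ is nef and big,
  \[
    h^0(mL) = \deg \pi \cdot D_W^\nu \frac{m^\nu}{\nu!} + o(m^\nu).
  \]

  Each $\pi^* E$ is the sum of its connected components. These are disjoint effective Cartier divisors, permuted transitively by the Galois group. Let $E'$ be one of them, and put $t = 4am$. Then
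  \begin{align*}
    h^0(mL) - h^0(mL - tE') &\leq h^0(tE', mL) \leq \frac{1}{q} h^0(t\pi^* E, mL) \\
    &\leq \frac{1}{q} \sum_{i=0}^{t-1} h^0\bigl(\pi^* E, \pi^*(mD_W - iE)\bigr).
  \end{align*}
  The divisor $(m + t)H - (mD_W - iE) = m(H - D_W) + i(H + E) + (t - i)H$ is base point free. Multiplying by a section that vanishes at no associated point of $\pi^* E$, we bound each term of the sum by
  \[
    h^0\bigl(\pi^* E, (m + t)\pi^* H\bigr) = \deg \pi \cdot (H^{\nu - 1} \cdot E) \frac{((4a + 1)m)^{\nu - 1}}{(\nu - 1)!} + o(m^{\nu - 1}).
  \]
  By the choice of $q$, for all large $m$ and all $E'$ we get
  \begin{equation}
    \label{eqn:half}
    h^0(mL - 4amE') \geq \tfrac{1}{2} h^0(mL).
  \end{equation}

  Fix such an $m$ for which $mL$ defines a birational map. View $H^0(mL)$ as a space of rational functions, and choose a basis $\phi_1 = 1, \phi_2, \dots, \phi_M$. By \eqref{eqn:half}, for each $E'$ there is another basis $\mathcal{B}_{E'}$, at least half of whose elements lie in $H^0(mL - 4amE')$. Let $\mathcal{L}$ be the union of these bases, regarded as linear forms in $\xx = (\phi_1, \dots, \phi_M)$, and let $\mathcal{H}$ be given by Theorem \ref{thm:subspace}. As the $\phi_j$ are linearly independent, there is a dense open $W'' \subseteq W' \setminus \Supp L$ on which $\xx$ is injective, avoids $\mathcal{H}$, and is a zero of no form in $\mathcal{L}$.

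  Now fix $F$ and $S$, and let $x \in W''(F)$ be a point at which all the $\phi_j$ are $S$-integral. For $v \in S$, choose non-negative Weil functions $\lambda_{L,v}$ and $\lambda_{E',v}$. The implied constants below do not depend on $x$. Since the components of each $\pi^* E$ are disjoint, at most one of their Weil functions is large at $x$. So there is some $E'$, depending on $x$ and $v$, with
  \[
    \lambda_{L,v}(x) \leq a \lambda_{E',v}(x) + O(1).
  \]
  Each $\phi \in H^0(mL)$ satisfies $\log|\phi(x)|_v \leq m\lambda_{L,v}(x) + O(1)$. Each $\phi \in H^0(mL - 4amE')$ satisfies
  \[
    \log|\phi(x)|_v \leq m\lambda_{L,v}(x) - 4am\lambda_{E',v}(x) + O(1) \leq -3m\lambda_{L,v}(x) + O(1).
  \]
  Summing over the basis $\mathcal{B}_{E'}$ gives
  \[
    \sum_{l \in \mathcal{B}_{E'}} \log|l(\xx)|_v \leq -Mm\lambda_{L,v}(x) + O(1) \leq -M\log\|\xx\|_v + O(1).
  \]
  For $v \notin S$ we have $\|\xx\|_v = 1$. So the left side of the inequality in Theorem \ref{thm:subspace} is at least $2Mh(\xx) - O(1)$. Taking $\varepsilon = 1/2$, we find that $h(\xx)$ is bounded, and Northcott's theorem finishes the proof.
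\end{proof}

\section{Implications for complements of divisors}
\label{section:complements}
We now turn to the test case proposed in \cite[\S6]{Has21}. The dimension hypothesis there requires the unipotent fundamental group to be infinite-dimensional, and in particular non-abelian. The following observation, which is surely known to experts, shows that non-density is then already a consequence of Laurent's theorem.

\begin{proposition}
  \label{prop:unipotent}
  Let $X$ be the complement in $\proj^n$ of a divisor with $s + 1$ irreducible components, defined by forms $F_0, \dots, F_s$ over $\Qbar$. If the unipotent fundamental group of $X$ is non-abelian, then the units $u_i = F_i^{\deg F_0}/F_0^{\deg F_i}$, for $1 \leq i \leq s$, are algebraically dependent. Consequently, no integral set is Zariski-dense in $X$.
\end{proposition}
\begin{proof}
  The forms $du_i/u_i$ give a basis of $H^1(X, \CC)$. If the $u_i$ are algebraically independent, the pairwise wedge products of these forms are linearly independent. Being logarithmic, they remain independent in $H^2(X, \CC)$ \cite[\S3.2]{Del71}. The kernel of the cup product $\bigwedge^2 H^1 \to H^2$ is dual to the second graded piece of the lower central series, so the unipotent fundamental group is abelian.

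  Thus, in the non-abelian case, the closure of the image of $(u_i)\colon X \to \mathbb{G}_m^s$ is a proper subvariety. It is not a translate of a subtorus, since the $u_i$ are multiplicatively independent modulo constants. By \cite{Lau84}, its $S$-unit points are not Zariski-dense.
\end{proof}

In contrast, Theorem \ref{thm:main} applies to many complements of divisors with only two components, whose unipotent fundamental group is one-dimensional. Here is a family of examples. For a smooth subvariety $V \subset \proj^n$, let $V^\vee \subset \check{\proj}^n$ denote the dual variety.

\begin{proposition}
  \label{prop:dual}
  Let $V \subset \proj^n$ be a smooth projective variety over $\Qbar$ of dimension $d \geq 2$, and let $H$ be a smooth hyperplane section. Suppose the restriction $H^{d-1}(V, \CC) \to H^{d-1}(H, \CC)$ is not surjective. Then no integral set is Zariski-dense in $\check{\proj}^n \setminus (V^\vee \cup H^\vee)$.
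\end{proposition}
\begin{proof}
  Let $X \subset \aff^{n+1}$ be the preimage of this variety in the space of non-zero linear forms. After enlarging $S$ so that $\OO_{F,S}$ is principal and has infinitely many units, a dense integral set downstairs gives one in $X$. So it suffices to treat $X$.

  Let $h$ be the linear form defining $H$, and write $V_s$ for the hyperplane section defined by $s \in X$. Fix $\lambda \in \CC^\times$ of infinite order, and let $\mathcal{K}$ be the rank one local system on $\mathbb{G}_m$ with monodromy $\lambda$. The divisors $H \cup V_s$ form a family with simple normal crossings, so the spaces
  \[
    \LL_s = H^d_c\bigl(V \setminus (H \cup V_s), (s/h)^* \mathcal{K}\bigr)
  \]
  form a local system $\LL$ on $X$.

  For general $s$, the line $\{s - ch : c \in \aff^1\}$ is a Lefschetz pencil with smooth fiber $H$ at infinity. By hypothesis, its local system $\mathcal{E}$ of vanishing cohomology is non-zero. So $V^\vee$ is a hypersurface, and by biduality its degree $\mu$, which is the number of singular fibers, is at least $2$. By Lefschetz theory \cite[\S4.3]{Del80}, the local system $\mathcal{E}$ is irreducible, and its monodromy around each singular fiber is a reflection or a transvection. Moreover, the higher direct images of the pencil are constant, apart from one summand $j_* \mathcal{E}$ in degree $d - 1$, where $j$ is the inclusion of the smooth locus.

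  Since $H^*_c(\mathbb{G}_m, \mathcal{K}) = 0$, the constant summands and the base locus contribute nothing to $\LL$. Therefore
  \[
    \LL_{s - ch} = H^1_c\bigl(\aff^1 \setminus \{c\}, j_* \mathcal{E} \otimes (x - c)^* \mathcal{K}\bigr).
  \]
  The coefficient sheaf has no local invariants at $c$ or at $\infty$, so this is the middle convolution of $\mathcal{E}$ with $\mathcal{K}$. By \cite[\S3.3]{Kat96}, it is irreducible of rank $\mu$, and its monodromy around each singular fiber has eigenvalues $\pm\lambda, 1, \dots, 1$ and is semisimple. Each of these elements generates a Zariski-dense subgroup of a one-dimensional torus. The group they generate together is thus irreducible with connected Zariski closure. Hence $\LL$ is irreducible on every connected finite \'etale cover of $X$, and Corollary \ref{cor:monodromy}(2) applies.
\end{proof}

\section{Future directions}
\label{section:future}
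One expects the conclusion of Theorem \ref{thm:main} for every Zariski-dense representation in a simple group. Our method does not reach the representations that are quasi-unipotent at infinity, since the divisor $D$ is then zero. In particular, it says nothing about projective varieties, and it applies to a local system of geometric origin only through a deformation that moves the eigenvalues at infinity. The natural next case is that of non-rigid local systems on projective varieties. It stands to Theorem \ref{thm:main} as Faltings' theorem stands to Siegel's.

Because it rests on the Subspace Theorem, our proof gives no bound for the heights of the integral points. Two geometric questions also remain. We do not know whether $D$ is semiample in characteristic zero, as it is in a general reduction. And it would be interesting to prove Proposition \ref{prop:spectral} for local systems with coefficients of positive characteristic, perhaps by means of the harmonic maps to buildings used in \cite{CDY22}.

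\end{document}
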